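\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\nn}{{\mathfrak n}}

\begin{document}

\title[Geometric manifolds and algebraic submanifolds]{WHICH GEOMETRIC MANIFOLDS\\
ARE ALGEBRAIC?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed geometric three-manifolds which are isometric
to algebraic submanifolds of a Euclidean space, and the nilmanifolds
whose invariant vector fields can be made algebraic.
\end{abstract}

\maketitle

Nash proved that every closed manifold is diffeomorphic to an
algebraic submanifold of a Euclidean space \cite{N52}, and that every
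closed Riemannian manifold is isometric to a smooth one \cite{N56}.
We study the problem of obtaining both conclusions at once.

Manifolds, maps and tensors which are smooth and semialgebraic are
called \emph{Nash}; all our Nash manifolds lie in Euclidean spaces.
Call a closed connected Riemannian manifold \emph{algebraic} if it is
isometric to a Nash submanifold of some $\R^q$, with no restriction
on the degree or the codimension. For the geometries of Thurston
\cite{Sco} the answer is as follows.

\begin{theorem}\label{three}
Let $M$ be a closed Riemannian three-manifold locally isometric to one
of the eight models of Thurston.
\begin{enumerate}
\item If the model is $S^3$, $S^2\times\R$ or $\R^3$, then $M$ is
algebraic.
\item If the model is $H^3$, $H^2\times\R$, $\widetilde{SL}_2(\R)$ or
${\rm Sol}$, then $M$ is not algebraic.
\item If the model is ${\rm Nil}$, then $M$ is algebraic if and only
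if the base of its Seifert fibration has no cone point of order $3$,
$4$ or $6$.
\end{enumerate}
\end{theorem}

In particular, a finite quotient of an algebraic manifold need not be
algebraic. The main case is the third one, and it comes from a
classification valid in every dimension. Let $M=\Gamma\backslash N$
be a closed infranilmanifold. Thus $N$ is a simply connected nilpotent
Lie group, with Lie algebra $\nn$, and $\Gamma$ is a torsion free
lattice in $N\rtimes F$ which projects onto the finite group
$F\subset{\rm Aut}(N)$. An \emph{invariant metric} on $M$ is one
induced by an $F$-invariant inner product on $\nn$. Its \emph{isotropy
group} is the group of orthogonal automorphisms of $\nn$.

\begin{theorem}\label{nil}
The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\nn$ is the sum of two $F$-invariant abelian ideals;
\item[(b)] $M$ has a Nash structure for which the local vector fields
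induced by the left invariant fields of $N$ are Nash.
\end{enumerate}
If they hold, every invariant metric on $M$ is algebraic. If they
fail, no invariant metric whose isotropy group has abelian identity
component is algebraic.
\end{theorem}

For $F$ trivial, condition (a) holds for the real and complex
Heisenberg groups. It fails for the free two-step group on three
generators, and for every group of step at least three. We do not know
whether the assumption on the isotropy group in the last sentence can
be removed.

Theorem \ref{three} should be compared with the topological
restrictions on real loci of uniruled threefolds due to Koll\'ar,
Viterbo--Eliashberg and Mangolte--Welschinger, see \cite{Kol,MW}.
There the variety is constrained, while here it is arbitrary and only
the metric is prescribed. We are not aware of an earlier answer to the
metric problem. Our obstructions are obtained by extending the
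holonomy of $M$ to a complexification, and they adapt three methods
from the study of K\"ahler groups: the rank estimates for harmonic
maps of Siu, Sampson and Carlson--Toledo \cite{CT}, the fibration
theorems of Beauville and Arapura \cite{Ara}, and the weights of
Morgan \cite{Mor}. The construction in the opposite direction uses
complex multiplication. It is related to the observation of Bochnak
and Kucharz \cite{BK} that special algebraic models of the torus carry
topologically nontrivial algebraic complex line bundles.

\section{A splitting criterion}

In this section $\nn$ is a complex nilpotent Lie algebra and
$V=\nn/[\nn,\nn]$. A family of endomorphisms of $\nn$, polynomial in
some parameters, will be called \emph{moderate} if, for every $k$, its
action on $H^k(\nn)$ has degree at most $k$ in each parameter.

\begin{proposition}\label{criterion}
Let $\varphi_{s,t}$ be a moderate family, with $\varphi_{1,1}={\rm id}$,
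which acts on $V$ as
$$sP+tQ+stR,\qquad P,Q,R\in{\rm End}(V).$$
Let $V=V_0\oplus V_1$ be the decomposition into invariant subspaces on
which $1-Q$ is, respectively, nilpotent and invertible. Then the
preimages of $V_0$ and $V_1$ in $\nn$ are abelian ideals.
\end{proposition}

We start with one parameter.

\begin{lemma}\label{pencil}
Let $g(s)$ be a moderate family which acts on $V$ as $1+(s-s_0)X$.
Write $V=V_0\oplus V_1$, with $X$ nilpotent on $V_0$ and invertible on
$V_1$. Then $\nn$ has a grading $\nn=\nn_0\oplus\nn_1$, in degrees $0$
and $1$ only, such that $\nn_j$ projects onto $V_j$.
\end{lemma}

\begin{proof}
The successive quotients of the lower central series are quotients of
tensor powers of $V$. Hence the eigenvalues of $g(s)$ on $\nn$ are
fixed monomials in the polynomials $1+(s-s_0)\lambda$, where $\lambda$
runs over the nonzero eigenvalues of $X$. Let $m$ be the number of
nonconstant monomials and $w$ the sum of their degrees, with
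multiplicities. Then $\delta(s)=\det g(s)$ has degree $w$.

Take $s-s_0$ transcendental over the field generated by the
$\lambda$'s. The numbers $1+(s-s_0)\lambda$ are then multiplicatively
independent. Let $\nn_j$ be the sum of the generalized eigenspaces of
$g(s)$ corresponding to monomials of degree $j$. This is a grading of
$\nn$ with the required projections. It remains to prove that $w\le m$.

Let $c\in\Lambda^m\nn^*$ be the pull-back of a volume form of the
vector space $\nn/\nn_0$. It has weight $w$, and every form of weight
$w$ is divisible by $c$. In particular no $(m-1)$-form has weight $w$,
so $c$ is not exact. Moreover $dc=\xi\wedge c$, where
$\xi\in\nn_0^*$ is, up to sign, the trace of the adjoint action on
$\nn/\nn_0$. This trace vanishes by nilpotency. Thus $c$ defines a
nonzero class in $H^m(\nn)$, on which $g(s)$ acts by $\delta(s)$. By
moderation, $|\delta(s)|=O(|s|^m)$ along arbitrarily large values of
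$s$. Therefore $w\le m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Fix $(s_0,t_0)\in(\C^*)^2$ such that $\psi=\varphi_{s_0,t_0}$ is
invertible, and apply the lemma to $g(s)=\psi^{-1}\varphi_{s,t_0}$.
The ideal $\nn_1$ is abelian, and we claim that the subalgebra $\nn_0$
is abelian too. The projection $r:\nn\to\nn_0$ is a homomorphism, so
$$h(t)=r\circ\psi^{-1}\circ\varphi_{0,t}|_{\nn_0}$$
is a moderate family of endomorphisms of $\nn_0$. On the
abelianization of $\nn_0$ it acts as $(t/t_0)g(0)$, and $g(0)$ is
unipotent there. Hence $\det h(t)$ has degree $\sum jd_j$, where $d_j$
is the dimension of the $j$-th quotient of the lower central series of
$\nn_0$. But the determinant is the action on the top cohomology, so
its degree is at most $\sum d_j$. The claim follows.

Consequently $[\nn,\nn]\subset\nn_1\subset{\mathfrak c}$, where
${\mathfrak c}$ is the centralizer of $[\nn,\nn]$. This ideal does not
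depend on $(s_0,t_0)$. It is preserved by automorphisms, and so, by
density, by every $\varphi_{s,t}$. Let $\Delta(s,t)$ be the
determinant of $\varphi_{s,t}$ on $\nn/{\mathfrak c}$. This space is a
quotient of $V$ in which the image of $\nn_1$ vanishes, so $g(s)$ is
unipotent on it. Thus $\Delta(s,t_0)$ is independent of $s$. Since
$(s_0,t_0)$ is generic, and the hypotheses are symmetric in $s$ and
$t$, the polynomial $\Delta$ is constant, equal to $1$. On the other
hand $\varphi_{0,0}$ vanishes on $V$. It follows that
${\mathfrak c}=\nn$, that is, $[\nn,\nn]$ is central.

Finally take $(s_0,t_0)=(1,1)$, for which $X=P+R=1-Q$. The preimage of
$V_j$ is $\nn_j+[\nn,\nn]$, and this is now an abelian ideal.
\end{proof}

\section{Complexification of the holonomy}

Let $M$ be a closed connected Nash manifold, with universal cover
$\widetilde M$ and fundamental group $\Gamma$. Let $G\supset\Gamma$ be
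a closed transitive group of isometries of some metric on
$\widetilde M$, with stabilizer $K$. The orbit of a frame identifies
$B=\Gamma\backslash G$ with a principal $K$-subbundle of the frame
bundle of $M$. We say that $G$ is \emph{compatible} with the Nash
structure if $B$ is a Nash submanifold and the Maurer--Cartan form of
$G$ induces a Nash form on $B$.

Condition (b) of Theorem \ref{nil} says that $N\rtimes F$ is
compatible. Also, if $M$ carries a locally homogeneous Nash metric,
then the full group ${\rm Isom}(\widetilde M)$ is compatible. Indeed,
by Singer's theorem \cite{Sin}, $B$ is then the set of orthonormal
frames in which the curvature and finitely many of its covariant
derivatives have prescribed components, so it is semialgebraic. The
components of the tautological form and of the Levi-Civita form are
Nash, are induced by left invariant forms of $G$, and span the
cotangent spaces of $B$. Hence the Maurer--Cartan form is a constant
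linear combination of them.

\begin{lemma}\label{extension}
Suppose that $G$ is compatible, and let $r:G\to GL(E)$ be a real
representation. Let $H\subset GL(E_\C)$ be the stabilizer of finitely
many real tensors fixed by $G$. Then there exist a smooth connected
affine variety $U$, with a real structure $\sigma$ having $M$ as a
component of its fixed locus, and a homomorphism $\rho:\pi_1(U)\to H$,
such that
$$\rho\circ\iota_*=r|_\Gamma,\qquad \rho\circ\sigma_*=\overline\rho.$$
Here $\iota:M\to U$ is the inclusion, and the base point lies in $M$.
\end{lemma}

\begin{proof}
As a $K$-module, $E$ is a summand of a sum of tensor powers of the
isotropy representation. So $B\times_KE$ is a Nash vector bundle, the
image of a Nash projector $p$ in a trivial bundle. The Maurer--Cartan
form defines on it a flat Nash connection $p(d+A)$ with monodromy
$r|_\Gamma$, and the given tensors define parallel Nash sections.

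By the theorem of Artin and Mazur \cite[Theorem 8.4.4]{BCR}, $M$ is
Nash diffeomorphic to a component of a nonsingular irreducible real
algebraic set on which $p$, $A$ and these sections are polynomial.
Complexify this set, and remove the singular locus by inverting the
sum of the squares of its real equations. The identities which express
flatness and parallelism persist on the resulting variety $U$, because
$M$ is Zariski dense. Let $\rho$ be the monodromy. It satisfies the
second identity since all the data are defined over $\R$.
\end{proof}

A $\sigma$-invariant subgroup of finite index in $\pi_1(U)$ defines a
finite cover which is again an affine variety. The involution lifts to
it, and fixes the finite cover of $M$ through the base point.

We shall use three facts about a smooth connected quasi-projective
variety $U$.

\smallskip
\noindent{\bf (I)} Let $\rho$ be a Zariski dense representation of
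$\pi_1(U)$ in a connected complex semisimple group of adjoint type,
with symmetric space $Y$. Then there is a unique $\rho$-equivariant
pluriharmonic map $h:\widetilde U\to Y$ which is tame and pure
imaginary. The values of its Higgs field
$\theta(\xi)=\frac12(dh(\xi)-i\,dh(J\xi))$ at any one point commute.
This is due to Jost--Zuo and Mochizuki \cite{JZ},
\cite[Chapter 25]{Mo1}, \cite[Appendix]{Mo2}. The two conditions at
infinity concern the poles and the residues of the eigenvalues of
$\theta$, and they are preserved when $U$ and $\rho$ are both
conjugated.

\smallskip
\noindent{\bf (II)} A Zariski dense representation
$\pi_1(U)\to{\rm Aff}(\C)$ factors through the fundamental group of an
orbifold curve \cite{Ara}, \cite[\S5]{ACM}. That group is not
virtually abelian, hence it is Fuchsian. Therefore every solvable
subgroup of $\pi_1(U)$ has virtually cyclic image in ${\rm Aff}(\C)$.

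\smallskip
\noindent{\bf (III)} The Malcev Lie algebra ${\mathfrak u}$ of
$\pi_1(U)$ carries a mixed Hodge structure. The bracket and the
natural maps $H^k({\mathfrak u})\to H^k(U)$ from its continuous
cohomology are morphisms of mixed Hodge structures \cite{Mor},
\cite[\S5]{Hai}. They therefore respect Deligne's bigrading $I^{p,q}$
over $\C$. On $H^k(U)$ only the types with $0\le p,q\le k$ and
$p+q\ge k$ occur \cite{Del}.

\begin{proposition}\label{semisimple}
Let $M$ be a closed locally homogeneous manifold. If
${\rm Isom}(\widetilde M)^0$ has a noncompact simple quotient, or if
$\widetilde M={\rm Sol}$, then $M$ is not algebraic.
\end{proposition}

\begin{proof}
Suppose that $M$ is algebraic, and set $G={\rm Isom}(\widetilde M)$.

In the first case let ${\mathfrak s}\ne0$ be the largest semisimple
quotient of the Lie algebra of $G$ without compact factors. Apply
Lemma \ref{extension} with $E={\mathfrak s}$ and
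$H={\rm Aut}({\mathfrak s}_\C)$. After a finite cover $\rho$ takes
values in $H^0$, and it is Zariski dense by Borel's density theorem.
Complex conjugation acts on the symmetric space $Y$ of $H^0$, and its
fixed locus is the symmetric space $Y_\R$ of ${\mathfrak s}$. By
uniqueness, the map $h$ of (I) intertwines this conjugation with the
lift of $\sigma$. It thus induces a $\Gamma$-equivariant map
$h_0:\widetilde M\to Y_\R$.

Let us show that $h_0$ is surjective. Since $K$ fixes a point of
$Y_\R$, there is a $G$-equivariant fibration $\widetilde M\to Y_\R$.
It has a continuous section, because the base is contractible, and it
is at bounded distance from $h_0$, because $M$ is compact. The
composition of $h_0$ with the section is then at bounded distance from
the identity of $Y_\R$. It is properly homotopic to the identity along
geodesics, and so it is onto.

By Sard's theorem $h_0$ is a submersion at some point $x$. Let
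${\mathfrak s}={\mathfrak k}\oplus{\mathfrak p}$ be the Cartan
decomposition at $h_0(x)$; the tangent space of $Y$ there is
${\mathfrak p}\oplus i{\mathfrak k}$. If $\xi$ is tangent to $M$, then
$d\sigma$ fixes $\xi$ and reverses $J\xi$. Hence
$dh(\xi)\in{\mathfrak p}$ and $dh(J\xi)\in i{\mathfrak k}$. It follows
that $\theta(T_x\widetilde M)$ is an abelian subalgebra of the
\emph{real} algebra ${\mathfrak s}$, and that it projects onto
${\mathfrak p}$. So $Y_\R$ has a local frame of commuting Killing
fields, and is flat. This is absurd.

For ${\rm Sol}$, apply Lemma \ref{extension} to the adjoint
representation, with $H={\rm Aut}({\mathfrak{sol}}_\C)$. Take a basis
with $[e_0,e_1]=e_1$ and $[e_0,e_2]=-e_2$. The elements of $H^0$ are
$$e_0\mapsto e_0+ue_1+ve_2,\qquad e_1\mapsto ae_1,\qquad
e_2\mapsto be_2,$$
and $z\mapsto az+u$ defines a homomorphism $H^0\to{\rm Aff}(\C)$. The
image of the solvable lattice $\Gamma\cap{\rm Sol}$ contains a
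nontrivial translation and an element with $|a|\ne1$. It is Zariski
dense, and hence not virtually cyclic. This contradicts (II), applied
to the finite cover defined by $\rho^{-1}(H^0)$.
\end{proof}

We return to the notation of Theorem \ref{nil}, and put
$\Lambda=\Gamma\cap N$, $\widehat M=\Lambda\backslash N$ and
$V=\nn/[\nn,\nn]$.

\begin{proposition}\label{necessary}
Let $K\supset F$ be a compact subgroup of ${\rm Aut}(N)$, with $K^0$
abelian. If $N\rtimes K$ is compatible with a Nash structure on
$M=\Gamma\backslash N$, then $\nn$ is the sum of two $F$-invariant
abelian ideals.
\end{proposition}

\begin{proof}
Take a faithful real representation of the algebraic group
$H=N_\C\rtimes K_\C$. By Chevalley's theorem $H$ is the stabilizer of
the line spanned by a real tensor $v$. Since $K$ is compact, $H$ acts
on this line by signs, and so it is the stabilizer of $v\otimes v$.
Lemma \ref{extension} gives $\rho:\pi_1(U)\to H$.

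We claim that the image of $\pi_1(U)$ in $K_\C$ is finite. Let $\Pi$
be the preimage of the torus $K^0_\C$, which acts faithfully on
$V_\C$. Decompose $V_\C$ into eigenlines. If the claim fails, then
$\Pi$ acts on one of them, say $\ell$, by a character with infinite
image. The projection $V\to\ell$ is onto, because its image is a
nonzero real subspace invariant under all rotations. Consider the
induced homomorphism $\Pi\to{\rm Aff}(\ell)$. It sends $\Lambda$ to a
group of translations which spans $\ell$ over $\R$. So it is Zariski
dense, while the image of the nilpotent group $\Lambda$ contains
$\Z^2$. This contradicts (II).

Let $U'$ be the finite Galois cover defined by $\rho^{-1}(N_\C)$. It
contains $\widehat M$. The inclusion and $\rho$ induce homomorphisms
$$\nn_\C\stackrel{\iota_*}{\longrightarrow}{\mathfrak u}
\stackrel{\rho_*}{\longrightarrow}\nn_\C$$
whose composition is the identity, where ${\mathfrak u}$ is the
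complex Malcev algebra of $\pi_1(U')$. Let $\tau_{s,t}$ act on the
component $I^{-p,-q}$ of ${\mathfrak u}$ by $s^pt^q$. Here $p,q\ge0$,
since the quotients of the lower central series are quotients of
tensor powers of $H_1(U')$. Therefore
$$\varphi_{s,t}=\rho_*\circ\tau_{s,t}\circ\iota_*$$
is a polynomial family of endomorphisms of $\nn_\C$. By (III) and
Nomizu's theorem \cite{Nom}, its action on cohomology is the
composition
$$H^k(\nn_\C)\to H^k(U',\C)\to H^k(U',\C)\to
H^k(\widehat M,\C)=H^k(\nn_\C),$$
in which the middle arrow is $s^pt^q$ on $I^{p,q}$. Hence the family
is moderate, and the case $k=1$ shows that it acts on $V_\C$ as
$sP+tQ+stR$.

The bigrading of $H^1(U',\C)$ is preserved by deck transformations. It
is also preserved by the antilinear map
$\alpha\mapsto\overline{\sigma^*\alpha}$, which respects the weight
filtration, the Hodge filtration and the conjugate of the latter. The
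two outer arrows above commute with the action of $\Gamma$ by
conjugation, and they intertwine this antilinear map with complex
conjugation on $V_\C^*$. Consequently $Q$ is real and commutes with
$F$. The two ideals of Proposition \ref{criterion} are then real and
$F$-invariant.
\end{proof}

\begin{remark}
If $H^1(U')$ has pure type $(1,1)$, then $Q=0$, and Proposition
\ref{criterion} shows that $\nn$ is abelian. So a nonabelian example
requires holomorphic one-forms on a compactification of $U'$. This
explains the elliptic curve in the next section.
\end{remark}

\section{Construction of algebraic models}

\begin{proposition}\label{sufficient}
In Theorem \ref{nil}, condition {\rm (a)} implies condition {\rm (b)}.
\end{proposition}

\begin{proof}
The algebra ${\mathfrak z}=[\nn,\nn]$ lies in both ideals, and so it is
central. Write $V=V_0\oplus V_1$, where the $V_j$ are $F$-invariant and
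have abelian preimages in $\nn$. Choose also an $F$-invariant linear
splitting $\nn=V\oplus{\mathfrak z}$. The manifold $\widehat M$ is a
principal bundle over a torus $T=V/L$, whose group $C$ is a torus with
Lie algebra ${\mathfrak z}$. The Maurer--Cartan form is a pair
$(\omega,\gamma)$, where $\omega$ is the tautological $V$-valued form
on $T$, and $\gamma$ is a connection with
$$d\gamma=-\tfrac12[\omega,\omega].$$
The group $F=\Gamma/\Lambda$ acts freely on $\widehat M$ and affinely
on $T$, and both forms are equivariant. We shall find a Nash structure
on $\widehat M$ for which $\omega$, $\gamma$ and the action of $F$ are
Nash. This suffices, because invariant polynomials embed the quotient
as a Nash manifold.

\smallskip
\emph{The base.} The torus $T$ is a component of the real locus of the
abelian variety
$$A=V_\C/(L+iL),$$
on which $F$ acts by real automorphisms. The Hermitian forms with
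entries in $\Z[i]$ span all Hermitian forms, so $H^{1,1}(A)$ is spanned
by Chern classes of line bundles. Let $U\subset A$ be a real,
$F$-invariant affine open set containing $T$. To get one, remove the
translates under $F$ of a quadric section without real points.

Let $z_j:V_\C\to(V_j)_\C$ be the projections. By Grothendieck's
algebraic de Rham theorem \cite{Gro}, the class of
$dz_0+d\overline{z_1}$ is represented on $U$ by a closed algebraic
$V_\C$-valued form $\beta$. By averaging, we may take $\beta$ real and
$F$-equivariant. On $T$ we have $\beta=\omega+du$, with $u:T\to V$
equivariant. After subtracting from $\beta$ the differential of an
equivariant polynomial approximation of $u$, we may assume that $u$ is
$C^1$-small. Then ${\rm id}+u$ is an equivariant diffeomorphism of
$T$, which pulls $\omega$ back to $\beta$. Use it to transport the
Nash structure of $T$. From now on $\omega=\beta|_T$.

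Since the bracket vanishes on $V_0$ and on $V_1$, the class of
$[\beta,\beta]$ is the restriction of the class of
$2[dz_0,d\overline{z_1}]$, which has type $(1,1)$. We apply \cite{Gro}
again. Modulo differentials of Nash forms, each component of
$[\omega,\omega]$ is a complex linear combination of curvatures of
Nash connections on Nash complex line bundles over $T$. By a Nash
bundle we mean here a Nash subbundle of a trivial bundle.

Now we claim that \emph{an exact linear combination of such curvatures
has a Nash primitive}. The complex linear relations between integral
classes are generated by integral relations. Taking tensor products,
it is therefore enough to treat one line bundle with exact curvature.
As $H^2(T,\Z)$ is torsion free, this bundle has a smooth section
without zeros. Polynomial approximation and orthogonal projection give
a Nash section without zeros, and the connection form in this frame is
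the required primitive.

\smallskip
\emph{The bundle.} Embed $\widehat M$ equivariantly in an orthogonal
representation $W$ of $C\rtimes F$. Let $W^\circ$ be the open set on
which $C$ acts freely. The $C$-invariant polynomials embed
$W^\circ/C$, as a Nash manifold, in a representation of $F$. The
classifying map $T\to W^\circ/C$ can be approximated by an
$F$-equivariant Nash map: approximate by a polynomial, average, and
project to the nearest point. The two maps are equivariantly
homotopic, so they induce equivariantly isomorphic bundles. In this
way $\widehat M$ becomes an invariant Nash submanifold of $T\times W$.
The orthogonal complements of the orbits in $W$ give it an equivariant
Nash connection $\gamma_0$.

The line bundle associated with a character of $C$ is a Nash bundle in
the above sense. Indeed, a nowhere zero vector-valued function on
$\widehat M$ which transforms by that character can be approximated by
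polynomials, and then averaged over $C$.

\smallskip
\emph{The connection.} The form
$d(\gamma_0-\gamma)=d\gamma_0+\frac12[\omega,\omega]$ is exact on $T$.
By the claim it equals $d\eta$ for some Nash form $\eta$, which we may
take real and equivariant. So $\gamma-\gamma_0+\eta$ is a closed
equivariant form on $T$, and
$$\gamma-\gamma_0+\eta=\ell\circ\omega+df,$$
with $\ell:V\to{\mathfrak z}$ linear and $f:T\to{\mathfrak z}$ smooth
and equivariant. The gauge transformation $\exp(-f)$ commutes with
$F$, preserves $\omega$, and pulls $\gamma$ back to the Nash form
$\gamma_0-\eta+\ell\circ\omega$. Transporting the Nash structure by it
finishes the proof.
\end{proof}

It remains to pass from Nash metrics to Nash submanifolds. We combine
the spirals of \cite{N54} with the Fej\'er kernel argument for writing
positive trigonometric polynomials as sums of squares \cite{Dri}.

\begin{lemma}\label{embedding}
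Every Nash metric $g$ on a closed connected Nash manifold $M$ is
induced by a Nash embedding in a Euclidean space.
\end{lemma}

\begin{proof}
We may subtract from $g$ the metric induced by a small multiple of a
Nash embedding. So it is enough to find an isometric Nash immersion.

Suppose first that $M=(\R/2\pi\Z)^m$ and that the coefficients of $g$
are trigonometric polynomials. Choose finitely many $\nu\in\Z^m$ such
that the values of $g$ lie in the interior of the cone spanned by the
forms $(\nu\cdot d\theta)^2$. By a partition of unity,
$$g=\sum_\nu f_\nu\,(\nu\cdot d\theta)^2,\qquad f_\nu>0.$$
We can take the $f_\nu$ to be trigonometric polynomials: approximate
them, and correct the small error by a fixed linear right inverse.

Let $S=\{0,\dots,D\}^m$, and let $n_k$ be the number of pairs
$a,b\in S$ with $b-a=k$. For large $D$ we have
$$f_\nu=\sum_{a,b\in S}H^\nu_{ab}\,e^{i(b-a)\cdot\theta},\qquad
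H^\nu_{ab}=\widehat f_\nu(b-a)/n_{b-a}.$$
The Hermitian matrix $H^\nu$ is positive definite for large $D$,
because $|S|H^\nu$ is a Toeplitz matrix whose symbol tends uniformly
to $f_\nu$. Fix such a $D$. For any family $H=(H^\nu)$ of Hermitian
matrices put
$${\mathcal L}_\varepsilon(H)=\sum_\nu\sum_{a,b\in S}H^\nu_{ab}\,
e^{i(b-a)\cdot\theta}\,\big((\nu+\varepsilon a)\cdot d\theta\big)
\big((\nu+\varepsilon b)\cdot d\theta\big).$$
These linear maps take values in one finite dimensional space, that of
real symmetric tensors with frequencies in $S-S$. The map
${\mathcal L}_0$ is onto, and it sends a positive definite family to
$g$. Hence, for a large integer $\lambda$, the equation
${\mathcal L}_{1/\lambda}(H)=g$ also has a positive definite solution.
Write it as $H^\nu=B_\nu^*B_\nu$. The trigonometric polynomial map
with components
$$\lambda^{-1}B_\nu\big(e^{i(\lambda\nu+a)\cdot\theta}\big)_{a\in S}
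\in\C^S$$
induces exactly the metric $g$.

In the general case, by the theorem of Artin and Mazur, we may assume
that $M\subset(-1,1)^q$ is a component of a nonsingular algebraic set
$X$, and that $g$ is the restriction of a polynomial tensor. Choose a
polynomial $f$ with $0<f<1$ on $M$ and $f<0$ on
$(X\setminus M)\cap[-1,1]^q$. On the torus with coordinates
$\theta_0,\dots,\theta_q$ put $c=(\cos\theta_1,\dots,\cos\theta_q)$.
Let the functions $p_k$ be $\cos^2\theta_0-f\circ c$ and the
compositions with $c$ of generators of the ideal of $X$. Their zero
set $Z$ is a union of disjoint Nash copies of $M$, and along $Z$ the
common kernel of the $dp_k$ is $TZ$. By compactness, the tensor
$$c^*g+\mu\sum_k\big(dp_k^2+p_k^2\,|d\theta|^2\big)$$
is positive definite on the whole torus for large $\mu$. It restricts
to $g$ on each copy of $M$, and the first case applies to it.
\end{proof}

We can now prove Theorem \ref{nil}. The equivalence of (a) and (b)
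follows from Proposition \ref{sufficient} and from Proposition
\ref{necessary} with $K=F$. Under (b) every invariant metric is Nash,
hence algebraic by Lemma \ref{embedding}. Conversely, suppose that an
invariant metric with isotropy group $K$ is algebraic. The full
isometry group of $N$ is $N\rtimes K$ \cite{Wol}, so this group is
compatible. If $K^0$ is abelian, Proposition \ref{necessary} gives (a).

Let us turn to Theorem \ref{three}. Part (2) is contained in
Proposition \ref{semisimple}. In part (3), $M$ is an infranilmanifold,
the isotropy group is $O(2)$, and $F\subset O(2)$ is the point group
of the Euclidean base orbifold \cite{Sco}. The maximal abelian ideals
of the Heisenberg algebra are the preimages of the lines of $V=\R^2$.
So (a) holds if and only if $F$ preserves each of two distinct lines.
This means that $F$ contains no rotation of order greater than two,
which is the stated condition on cone points.

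In part (1), flat manifolds are covered by Theorem \ref{nil}. For the
other two models it is enough, by Lemma \ref{embedding}, to present
$M$ as the quotient of a Nash Riemannian manifold by a finite group of
Nash isometries. This is clear for $S^3$. For $S^2\times\R$, the group
$\Gamma\subset O(3)\times{\rm Isom}(\R)$ has a normal subgroup of
finite index generated by $(x,t)\mapsto(e^{lA}x,t+l)$, where
$A\in{\mathfrak{so}}(3)$ and either $A=0$ or $e^{lA}$ has infinite
order. By normality, every element $(x,t)\mapsto(Ox,\pm t+c)$ of
$\Gamma$ satisfies $OAO^{-1}=\pm A$. In the coordinate $y=e^{-tA}x$
the corresponding cover is $S^2\times\R/l\Z$, with metric
$|dy+Ay\,dt|^2+dt^2$ and deck transformations
$(y,t)\mapsto(e^{-cA}Oy,\pm t+c)$. All of these are Nash when
$\R/l\Z$ is viewed as a round circle. This completes the proof.

One case of Theorem \ref{nil} is left open. Can a nilmanifold which
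violates (a) have an algebraic invariant metric with a nonabelian
connected isotropy group? The most symmetric metric on the free
two-step group with three generators is a natural test. The proof of
Proposition \ref{necessary} shows that, in such an example, the flat
$K$-bundle would have finite monodromy on $M$ but infinite monodromy
on the complexification.

\end{document}
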